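\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Sp}{\mathbb S}
\newcommand{\im}{\operatorname{Im}}

\title{THE NUMBER OF RESONANCES OF A CONVEX SCATTERER,\\ UNIFORMLY IN ITS SHAPE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to dimensional constants, how the number of resonances of a convex scatterer depends on its shape. For a convex Dirichlet obstacle in $\R^3$ with diameter $D$ and surface area $\Sigma$, the number of resonances of modulus less than $r$ is comparable, with absolute constants, to
\[
(Dr)^2\Big(1+\frac{Dr}{\log(2+D^2/\Sigma)}\Big)
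\]
for all $r$ above an explicit logarithmic threshold. For centrally symmetric bodies the same law holds for barriers of every height, uniformly in the height, and it begins at a fixed multiple of the modulus of the first resonance. We also locate the first resonance of every convex barrier or obstacle up to an absolute constant. In each dimension $d\geq2$ we prove an upper bound on the resonance density of all potentials supported in a given convex body, and show that generic potentials attain it up to a dimensional constant. This density is proportional to the $d$th power of the diameter. It depends logarithmically on the intermediate widths, and its order of magnitude is independent of the smallest width.
\end{abstract}

\section{INTRODUCTION}

Let $V\in L^\infty_c(\R^d)$. The cut-off resolvent of $-\Delta+V$ continues meromorphically from the half-plane $\im\lambda>0$, to $\C$ if $d$ is odd and to the logarithmic cover of $\C\setminus\{0\}$ if $d$ is even. Its poles are the resonances; see \cite{DZ}. For odd $d$, let $n_V(r)$ be the number of resonances with $0<|\lambda|<r$, counted with multiplicity. For even $d$ we fix $m\in\Z\setminus\{0\}$ and count only those with $m\pi<\arg\lambda<(m+1)\pi$. In both cases put $N_V(r)=\int_0^r n_V(t)\,dt/t$.

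On the line a single geometric quantity governs the count. Zworski \cite{Z1} proved that
\begin{equation}\label{eq:1d}
n_V(r)=\frac2\pi\operatorname{diam}(\operatorname{supp}V)\,r+o(r).
\end{equation}
In higher dimensions $n_V(r)=O(r^d)$, by Zworski \cite{Z3} and Vodev \cite{Vo1,Vo2}. If $V$ is supported in a ball of radius $a$, then $\varlimsup r^{-d}N_V(r)\leq c_da^d/d$ with an explicit constant $c_d$ \cite{St,DV,Cu}. Cunningham \cite{Cu} showed that equality holds for a generic potential in the ball. These results leave open which feature of a non-spherical scatterer takes over the role of the diameter in \eqref{eq:1d}. We answer this question, up to dimensional constants, for convex scatterers.

Let $K\subset\R^d$ be a convex body, that is, a compact convex set with nonempty interior. Let $a_1\geq\dots\geq a_d>0$ be the semi-axes of the ellipsoid of largest volume contained in $K$. By John's theorem \cite{J} they are comparable to the successive widths of $K$. Define
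\begin{equation}\label{eq:def}
L_j:=\log\frac{ea_1}{a_j},\qquad
\Gamma(K):=\frac{a_1^d}{L_1L_2\cdots L_{d-1}} .
\end{equation}
Note that $L_1=1$ and that $a_d$ does not enter $\Gamma(K)$.

Our main result concerns $d=3$, and it is neither generic nor asymptotic. For $0<g<\infty$ let $H_{K,g}=-\Delta+g1_K$, and let $H_{K,\infty}$ be the Dirichlet Laplacian on $\R^3\setminus K$. Write $n_{K,g}(r)$ for the number of resonances of modulus less than $r$, and set
\[
\kappa:=\log\Big(eL_2+\frac1{ga_2a_3}\Big)\geq1 .
\]

\begin{thm}\label{thm:main}
There are absolute constants $c,C>0$ such that the following holds for every convex body $K\subset\R^3$ and every $g\in(0,\infty]$.
\begin{enumerate}
\item[(a)] The smallest modulus $r_1$ of a resonance of $H_{K,g}$ satisfies $c\kappa\leq a_1r_1\leq C\kappa$.
\item[(b)] For all $r>0$,
\[
n_{K,g}(r)\leq C(a_1r)^2\Big(1+\frac{a_1r}{L_2}\Big).
\]
\item[(c)] The reverse inequality
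\[
n_{K,g}(r)\geq c(a_1r)^2\Big(1+\frac{a_1r}{L_2}\Big)
\]
holds in each of the following cases:
\begin{enumerate}
\item[(i)] $K$ is centrally symmetric and $a_1r\geq C\kappa$;
\item[(ii)] $g=\infty$ and $a_1r\geq C\big(\kappa+\log(a_2/a_3)\big)$.
\end{enumerate}
\end{enumerate}
\end{thm}

The surface area of $K$ is comparable to $a_1a_2$, which gives the form stated in the abstract. As an example, take any convex obstacle with $a_1=1$ and $a_2\asymp a_3\asymp\varepsilon\ll1$. Its counting function passes through three regimes:
\[
n_{K,\infty}(r)\ \begin{cases}
=0,& r\leq c\log\log(1/\varepsilon),\\
\asymp r^2,& C\log\log(1/\varepsilon)\leq r\leq\log(1/\varepsilon),\\
\asymp r^3/\log(1/\varepsilon),& r\geq\log(1/\varepsilon).
\end{cases}
\]
The cubic law thus begins at wavelengths far larger than the thickness, and its coefficient is far larger than the volume $\varepsilon^2$.

The theorem also recovers the diameter from the resonances, as \eqref{eq:1d} does. There is an absolute constant $A$ such that
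\[
\operatorname{diam}K\asymp r_1^{-1}\,n_{K,\infty}(Ar_1)^{1/2}
\]
for every centrally symmetric convex obstacle. This follows from (a)--(c), because $\kappa\leq L_2$ when $g=\infty$.

We next turn to general potentials and all dimensions. For $\F=\R$ or $\C$, let $L^\infty(K;\F)$ be the space of bounded $\F$-valued functions supported in $K$.

\begin{thm}\label{thm:upper}
Let $d\geq2$. There is $C$, depending only on $d$, such that for every convex body $K\subset\R^d$ and every $V\in L^\infty(K;\C)$,
\[
\varlimsup_{r\to\infty}\frac{N_V(r)}{r^d}\leq C\,\Gamma(K).
\]
If $d$ is even, this holds for every $m\neq0$.
\end{thm}

\begin{thm}\label{thm:generic}
Let $d\geq2$ and $\F=\R$ or $\C$. There is $c>0$, depending only on $d$, such that for every convex body $K\subset\R^d$, all $V$ in a dense $G_\delta$ subset of $L^\infty(K;\F)$ satisfy
\[
\varlimsup_{r\to\infty}\frac{N_V(r)}{r^d}\geq c\,\Gamma(K).
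\]
If $d$ is even, this holds for all $m\neq0$ simultaneously.
\end{thm}

In the plane, therefore, the generic density is comparable to the square of the diameter, however thin the support. We deduce Theorem \ref{thm:generic} from a statement about lines of potentials, which controls all large $r$.

\begin{thm}\label{thm:lines}
Let $d\geq2$. There is $c>0$, depending only on $d$, with the following property. Every convex body $K\subset\R^d$ contains a box $Q_0$ such that, for each $V\in L^\infty(K;\C)$, the potentials $V_z=(1-z)V+z1_{Q_0}$ satisfy
\[
\varliminf_{r\to\infty}\frac{N_{V_z}(r)}{r^d}\geq c\,\Gamma(K)
\]
for all $z\in\C$ outside a set of one-dimensional Hausdorff measure zero.
\end{thm}

The upper bound $O(r^d)$ for obstacles in odd dimensions is due to Melrose \cite{M}. Lax and Phillips \cite{LP} found at least $cr^{d-1}$ purely imaginary resonances, and there is an analogue for potentials of one sign \cite{LP,Va}. Asymptotics of order $r^d$ for balls and for certain radial potentials are in \cite{Z2,St}. Maximal order of growth was proved for generic potentials in \cite{C1,CH1,CH2} and for many star-shaped obstacles in \cite{C3}. In even dimensions it was proved for potentials of one sign and for obstacles in \cite{C5,C6}. Cuenin \cite{Cn} gives non-asymptotic upper bounds in terms of norms of $V$ and the radius of a ball containing its support. The point of the theorems above is that the upper and lower bounds match, with constants independent of the shape and, in Theorem \ref{thm:main}, of the height of the barrier.

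We do not prove that $r^{-d}N_V(r)$ has a limit, and our constants are not sharp. We prove no lower bound valid for every real potential; for complex potentials none is possible \cite{C2}. Part (c) of Theorem \ref{thm:main} leaves open non-symmetric barriers of finite height. We also do not know whether the term $\log(a_2/a_3)$ in case (ii) is needed.

The proofs rest on one count. At frequency $r$, a convex body couples strongly to about $\prod_{j<d}(1+a_1r/L_j)$ functions on the sphere, and on the imaginary axis each of them is amplified by $e^{ca_1r}$. To turn this into a lower bound for the scattering determinant, we must keep the eigenvalues of the scattering matrix away from zero. For symmetric bodies we use a parity decomposition. For general obstacles we prove a quantitative form of the comparison theorem of Lax and Phillips \cite{LP}. Monotonicity of the scattering phase then rules out growth of the determinant without zeros.

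Several ingredients are taken from earlier work. Bounding determinants by singular values follows \cite{M,Z3,St}. The use of the imaginary axis in even dimensions is due to Christiansen \cite{C5}, and the passage from one example to generic potentials through subharmonic functions originates in \cite{C1,CH1}.

The paper is organized as follows. Section \ref{sec:2} introduces the determinants and proves the upper bounds and the resonance-free disc. Section \ref{sec:3} studies the scattering matrix on the imaginary axis. Section \ref{sec:4} completes the proof of Theorem \ref{thm:main} and proves Theorems \ref{thm:lines} and \ref{thm:generic}.

\section{PRELIMINARIES AND UPPER BOUNDS}\label{sec:2}

Throughout, $c$ and $C$ denote positive constants that depend only on $d$ and may change from line to line. All our statements are invariant under rigid motions and scaling. So we assume that $a_1=1$, and that the ellipsoid is centered at the origin with axes along the coordinate axes. John's theorem gives
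\[
Q_0:=d^{-1/2}Q\subset K\subset dQ,\qquad Q:=\prod_{j=1}^d[-a_j,a_j].
\]
If $K$ is centrally symmetric then $K=-K$, since the ellipsoid is unique. Put
\[
\Phi(r):=r\prod_{j=1}^{d-1}\Big(1+\frac r{L_j}\Big).
\]
Then $\Phi(tr)\leq t^d\Phi(r)$ for $t\geq1$, and $\Phi(r)\sim\Gamma(K)r^d$ as $r\to\infty$. For $d=3$ and $r\geq1$ we have $\Phi(r)\asymp r^2(1+r/L_2)$.

\subsection{Singular values}

For $v\in L^2(\Sp^{d-1})$ let
\[
E(\lambda)v(x):=\int_{\Sp^{d-1}}e^{i\lambda x\cdot\omega}v(\omega)\,d\omega .
\]
We write $\langle\cdot,\cdot\rangle$ for bilinear pairings, and $\sigma_1(A)\geq\sigma_2(A)\geq\dots$ for the singular values of $A$.

\begin{lm}\label{lem:sv}
Let $|\lambda|=r\geq1$ and $M\geq1$. Suppose that an operator $A$ on $L^2(\Sp^{d-1})$ satisfies
\begin{equation}\label{eq:form}
|\langle Av,v'\rangle|\leq M\,\|E(\lambda)v\|_{C^1(dQ)}\,\|E(-\lambda)v'\|_{C^1(dQ)} .
\end{equation}
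Put $\rho=r+\log M$. Then there is $j_0\leq C\Phi(\rho)/\rho$ such that
\[
\sum_{j>j_0}\sigma_j(A)\leq\frac12,\qquad\text{and moreover}\qquad
\sum_j\log(1+\sigma_j(A))\leq C\Phi(\rho).
\]
\end{lm}

\begin{proof}
For $t\geq1$ consider the monomials $\omega^\alpha$ with $\alpha\cdot L:=\sum\alpha_jL_j\leq2t$. On the sphere we may replace $\omega_d^2$ by $1-\sum_{j<d}\omega_j^2$. This does not increase $\alpha\cdot L$, because $L_d\geq L_j$. Hence these monomials span a space of dimension at most $2\prod_{j<d}(1+2t/L_j)$. Let $\Pi_t$ be the orthogonal projection onto the span of the monomials and their products with $\omega_1,\dots,\omega_d$. Its rank is at most $C\Phi(t)/t$.

On $dQ$ we have $|x_j|\leq de\,e^{-L_j}$, so
\[
\sum_{\alpha\cdot L>2t}\frac{r^{|\alpha|}|x^\alpha|}{\alpha!}\leq e^{d^2er-2t}.
\]
Expanding the exponential gives $\|E(\lambda)(I-\Pi_t)v\|_{C^1(dQ)}\leq e^{Cr-2t}\|v\|$. We also have $\|E(\pm\lambda)v\|_{C^1(dQ)}\leq e^{Cr}\|v\|$. Thus, if $t_0$ is a sufficiently large dimensional multiple of $\rho$,
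\begin{equation}\label{eq:approx}
\|A\|\leq e^{t_0},\qquad \|A(I-\Pi_t)\|\leq e^{-t}\quad(t\geq t_0).
\end{equation}
Let $j_0$ be the rank of $\Pi_{t_0}$. Then
\[
\sum_{j>j_0}\sigma_j(A)\leq C\sum_{k\geq0}e^{-t_0-k}(t_0+k+2)^{d-1}\leq\frac12,
\]
again if the multiple is large enough. The first $j_0$ singular values contribute at most $j_0(t_0+1)\leq C\Phi(\rho)$ to the sum of logarithms.
\end{proof}

\subsection{Determinants and proof of Theorem \ref{thm:upper}}

Let $R_V(\lambda)=(-\Delta+V-\lambda^2)^{-1}$ and $T(\lambda)=V-VR_V(\lambda)V$. The scattering matrix is $S(\lambda)=I+A(\lambda)$, where
\begin{equation}\label{eq:A}
\langle A(\lambda)v,v'\rangle=\frac{\lambda^{d-2}}{2i(2\pi)^{d-1}}\,
\big\langle T(\lambda)E(\lambda)v,\,E(-\lambda)v'\big\rangle .
\end{equation}
Set $m=1$ when $d$ is odd, and in all dimensions define
\[
F_V(\lambda):=\det(I+mA(\lambda)),\qquad 0\leq\arg\lambda\leq\pi .
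\]
With finitely many exceptions, the zeros of $F_V$ in $\im\lambda>0$ correspond to the resonances counted by $n_V$, with the same moduli and multiplicities. Moreover, for each fixed $V\in L_c^\infty$ and $m$,
\begin{equation}\label{eq:jensen}
N_V(r)=\frac1{2\pi}\int_0^\pi\log|F_V(re^{i\theta})|\,d\theta+O(r^{d-1}).
\end{equation}
For odd $d$ see \cite{C4} and \cite[Proposition 3.2]{DV}. For even $d$ see \cite[Section 2]{CH2} and \cite[Lemma 2.2, Theorem 2.3]{Cu}.

Let $\mathbb B$ be a ball of radius $C$ containing $dQ$. We use the standard bound
\begin{equation}\label{eq:free}
\|1_{\mathbb B}R_0(\lambda)1_{\mathbb B}\|\leq C/|\lambda|,\qquad \im\lambda\geq0,\ |\lambda|\geq1 .
\end{equation}
If $V\in L^\infty(K;\C)$, $\im\lambda\geq0$ and $|\lambda|\geq C(|m|+\|V\|_\infty)$, a Neumann series shows that $T(\lambda)$ is holomorphic in $\lambda$ and $V$, with $\|T(\lambda)\|\leq2\|V\|_\infty$. Lemma \ref{lem:sv} then applies to $mA(\lambda)$ with $M=C|\lambda|^{d}$, and gives
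\begin{equation}\label{eq:Fupper}
\log|F_V(\lambda)|\leq\sum_j\log\big(1+\sigma_j(mA(\lambda))\big)\leq C\Phi(|\lambda|).
\end{equation}
Theorem \ref{thm:upper} follows from \eqref{eq:jensen} and \eqref{eq:Fupper}.

\subsection{Uniform estimates in three dimensions}

In this subsection $d=3$, and we consider $H_{K,g}$ with $0<g\leq\infty$.

\begin{prop}\label{prop:free}
Every resonance of $H_{K,g}$ satisfies $|\lambda|\geq c\kappa$.
\end{prop}

\begin{proof}
Let $u\neq0$ be a resonant state, extended by zero to $K$ if $g=\infty$. Since $u$ is outgoing, $u=-R_0(\lambda)\nu$, where $\nu=(\Delta+\lambda^2)u$ is a nonzero element of $H^{-1}$ supported in $K$. Put
\[
\mathcal I=\langle R_0(0)\nu,\bar\nu\rangle=\|\nu\|^2_{\dot H^{-1}}>0,\qquad \mathcal J=\langle u,\bar\nu\rangle .
\]
If $g<\infty$ then $\nu=g1_Ku$ and $\mathcal J=g\int_K|u|^2$. If $g=\infty$ then $\mathcal J=0$. With $k(x)=(e^{i\lambda|x|}-1)/(4\pi|x|)$ and $h=k*\nu$, we have
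\begin{equation}\label{eq:IJ}
\mathcal I+\mathcal J=-\langle h,\bar\nu\rangle .
\end{equation}
On any fixed ball the $H^2$ norm of $k$ is at most $C|\lambda|e^{C|\lambda|}$. Hence, on any fixed ball,
\[
\|h\|_{C^1}\leq C|\lambda|e^{C|\lambda|}\,\mathcal I^{1/2}.
\]

There is a function $\chi$, supported in a fixed ball and equal to $1$ near $K$, with $\|\chi\|^2_{H^1}\leq C/L_2$. For $a_2\geq1/100$ take a fixed cutoff. Otherwise multiply that cutoff by
\[
\min\Big(1,\ \frac{\log_+(1/|(x_2,x_3)|)}{\log(1/(5a_2))}\Big).
\]
Therefore
\[
|\langle h,\bar\nu\rangle|\leq\mathcal I^{1/2}\|\nabla(\chi h)\|\leq CL_2^{-1/2}\,\mathcal I^{1/2}\|h\|_{C^1}.
\]
For $g<\infty$ we also have $|\langle h,\bar\nu\rangle|\leq(g|K|)^{1/2}\mathcal J^{1/2}\sup_K|h|$, and $|K|\leq Ca_2a_3$. Inserting each bound in \eqref{eq:IJ} gives $e^{\kappa/2}\leq C|\lambda|e^{C|\lambda|}$. Since $\kappa\geq1$, this implies $|\lambda|\geq c\kappa$.
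\end{proof}

For $\im\lambda>0$ let $R(\lambda):H^{-1}(\R^3)\to H^1(\R^3)$ be the resolvent of $H_{K,g}$, extended by zero to $K$ if $g=\infty$. With $P_\lambda=-\Delta-\lambda^2$, set
\[
T(\lambda):=P_\lambda-P_\lambda R(\lambda)P_\lambda:\ H^1\to H^{-1}.
\]
For $g<\infty$ this agrees with the earlier definition. In all cases $\langle T(\lambda)f,f'\rangle$ depends only on the restrictions of $f$ and $f'$ to $K$, and \eqref{eq:A} defines the scattering matrix.

We use the following standard facts \cite[Sections 3.7 and 4.4]{DZ}, noting that $H_{K,g}$ has no eigenvalues and no real resonances. The matrix $S$ is holomorphic near the closed upper half-plane, it is unitary on $\R$, and $S(0)=I$. The zeros of $\det S$ in $\im\lambda>0$ are the negatives of the resonances, with the same multiplicities.

Let $Jv(\omega)=v(-\omega)$. If $K=-K$ then $S$ commutes with $J$. In the rest of this subsection, $s(\lambda)$ denotes either $\det S(\lambda)$ or, when $K=-K$, the determinant of the restriction of $S(\lambda)$ to even functions. In both cases $|s|=1$ on $\R$ and $s(-\bar\lambda)=\overline{s(\lambda)}$. Let $n_s(r)$ be the number of zeros of $s$ with $\im\lambda>0$ and $|\lambda|<r$. Then $n_s\leq n_{K,g}$, with equality for the full determinant.

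\begin{prop}\label{prop:3d}
For $r\geq1$ and $0<\theta<\pi$,
\begin{equation}\label{eq:supper}
\log|s(re^{i\theta})|\leq C\Phi(r)\Big(1+\log\frac1{\sin\theta}\Big)^3,
\end{equation}
and
\begin{equation}\label{eq:sjensen}
0\leq\int_0^r\frac{n_s(t)}t\,dt\leq\frac1{2\pi}\int_0^\pi\log|s(re^{i\theta})|\,d\theta .
\end{equation}
\end{prop}

\begin{proof}
Let $\lambda=re^{i\theta}$. For $x\geq0$ we have $|x-\lambda^2|\geq r^2\sin\theta$. The form of $H_{K,g}+1$ dominates the square of the $H^1$ norm, so the spectral theorem gives
\[
\|R(\lambda)\|_{H^{-1}\to H^1}\leq\sup_{x\geq0}\frac{1+x}{|x-\lambda^2|}\leq\frac3{\sin\theta},
\qquad \|T(\lambda)\|_{H^1\to H^{-1}}\leq\frac{4r^4}{\sin\theta}.
\]
A function $f\in C^1(3Q)$ has a Lipschitz extension, supported in a fixed ball, with $H^1$ norm at most $C\|f\|_{C^1(3Q)}$. Thus
\begin{equation}\label{eq:M}
A(\lambda)\text{ satisfies \eqref{eq:form} with }M=Cr^5/\sin\theta ,
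\end{equation}
and Lemma \ref{lem:sv} gives \eqref{eq:supper}.

For \eqref{eq:sjensen}, first let $g<\infty$. Choose $\arg s$ continuous on $\R$ with $\arg s(0)=0$; it is an odd function. Apply the argument principle in half-discs and integrate in the radius. This gives
\[
\int_0^r\frac{n_s(t)}t\,dt=\frac1{2\pi}\int_0^\pi\log|s(re^{i\theta})|\,d\theta+\frac1\pi\int_0^r\frac{\arg s(t)}t\,dt .
\]
For $\lambda>0$ regard $E=E(\lambda)$ as a map into $L^2(K)$. On that space $T=(g^{-1}+R_0(\lambda))^{-1}$ and $\im R_0(\lambda)=\lambda EE^*/(16\pi^2)$. These identities imply $\partial_gT=g^{-2}T^2$ and $S^*E^*T=E^*T^*$. Hence
\[
iS^*\partial_gS=\frac{\lambda}{8\pi^2g^2}\,E^*T^*TE\geq0 .
\]
So $\arg s(\lambda)$ is nonincreasing in $g$. It vanishes at $g=0$, which proves \eqref{eq:sjensen} for finite $g$.

Now let $g\to\infty$. By monotone convergence of forms the resolvents converge strongly on $L^2$ to the Dirichlet resolvent. By the uniform bound above they converge weakly as maps $H^{-1}\to H^1$. The projections in \eqref{eq:approx} do not depend on $g$, so the determinants converge locally uniformly in $\im\lambda>0$. Hurwitz's theorem on the left of \eqref{eq:sjensen}, and Fatou's lemma with the majorant \eqref{eq:supper} on the right, give the case $g=\infty$.
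\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
For $r\geq1$, Proposition \ref{prop:3d} gives
\[
n_{K,g}(r)\leq\int_r^{er}\frac{n_{K,g}(t)}t\,dt\leq C\Phi(r).
\]
For $c\leq r\leq1$ the bound follows by monotonicity. For $r<c$ the count is zero, by Proposition \ref{prop:free}.
\end{proof}

\section{THE SCATTERING MATRIX ON THE IMAGINARY AXIS}\label{sec:3}

In this section the scatterer is a nonnegative potential $V$ or, in dimension three, the obstacle $K$. For $\tau>0$ let $\|w\|_\tau^2=\|\nabla w\|^2+\tau^2\|w\|^2$, with inner product $(\cdot,\cdot)_\tau$. The Euler--Lagrange equation shows that
\begin{equation}\label{eq:var}
\langle T(i\tau)f,\bar f\rangle=\min_{w\in H^1(\R^d)}\Big(\|w\|_\tau^2+\int V|f-w|^2\Big).
\end{equation}
For the obstacle the last term is replaced by the constraint $w=f$ on $K$. By \eqref{eq:A},
\begin{equation}\label{eq:BJ}
A(i\tau)=i^{d-3}B(\tau)J,\qquad
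\langle B(\tau)v,\bar v\rangle=\frac{\tau^{d-2}}{2(2\pi)^{d-1}}\langle T(i\tau)f,\bar f\rangle,\quad f=E(-i\tau)v .
\end{equation}
In particular $B(\tau)\geq0$.

For a compact operator $B\geq0$, let $\mu_1^\pm(B)\geq\mu_2^\pm(B)\geq\dots$ be the positive eigenvalues of $\pm B^{1/2}JB^{1/2}$, completed by zeros if there are only finitely many. The nonzero eigenvalues of $BJ$ are the nonzero numbers among $\mu_j^+(B)$ and $-\mu_j^-(B)$. The min-max principle gives $\mu_j^\pm(B)\leq\sigma_j(B)$. We also have the comparison principle of \cite{LP}:
\begin{equation}\label{eq:comp}
B'\geq tB,\ t>0\quad\Longrightarrow\quad\mu_j^\pm(B')\geq t\mu_j^\pm(B).
\end{equation}
Indeed, $(tB)^{1/2}=B'^{1/2}X$ with $\|X\|\leq1$. So $tB^{1/2}JB^{1/2}=X^*B'^{1/2}JB'^{1/2}X$, and min-max applies.

\subsection{Many large eigenvalues}

The next lemma shows that the count in Lemma \ref{lem:sv} is sharp.

\begin{lm}\label{lem:lower}
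Define $B_0(\tau)$ by
\[
\langle B_0(\tau)v,\bar v\rangle=\frac1{|Q|}\int_{Q_0}|E(-i\tau)v|^2 .
\]
If $\tau\geq C$, then $\mu_j^\pm(B_0(\tau))\geq e^{c\tau}$ for $1\leq j\leq\lceil c\Phi(\tau)/\tau\rceil$.
\end{lm}

\begin{proof}
We have $B_0=|Q|^{-1}YY^*$, where $Y:L^2(Q_0)\to L^2(\Sp^{d-1})$ is given by
\[
Y\phi(\omega)=\int e^{\tau x\cdot\omega}\phi(x)\,dx .
\]
This map preserves parity, so $B_0$ commutes with $J$. It therefore suffices to find, for each parity, a space of dimension at least $c\Phi(\tau)/\tau$ on which $\|Y\phi\|^2\geq|Q|e^{c\tau}\|\phi\|^2$.

Let $\epsilon>0$ be a small dimensional constant, and put $n_j=\lfloor\epsilon\tau/L_j\rfloor$ for $j<d$. For multi-indices with $0\leq\alpha_j\leq n_j$ define the cells
\[
P=\prod_{j=1}^d[0,a_j/\tau],\qquad
P_\alpha=P+\frac{e_1}{2\sqrt d}+\frac1\tau\sum_{j<d}\alpha_ja_je_j .
\]
For small $\epsilon$ and large $\tau$ they lie in $Q_0\cap[0,\infty)^d$, and they have disjoint interiors. Their number is $\prod(n_j+1)$, which lies between $c\Phi(\tau)/\tau$ and $\tau^{d-1}$.

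Let $\phi=\sum b_\alpha1_{P_\alpha}$, $p(z)=\sum b_\alpha z^\alpha$ and $|b|^2=\sum|b_\alpha|^2$. Then
\[
Y\phi(\omega)=|P|\,q(\omega)\,e^{\tau\omega_1/(2\sqrt d)}\,p\big(e^{a_1\omega_1},\dots,e^{a_{d-1}\omega_{d-1}}\big),
\]
where $q(\omega)\geq e^{-d}$ is the mean of $e^{\tau x\cdot\omega}$ over $P$. We estimate this on the patch
\[
U=\Big\{\omega\in\Sp^{d-1}:\ \omega_d>0,\ \ \tfrac1{2d}\leq\omega_j\leq\tfrac1d\text{ for }j<d\Big\}.
\]
On $U$ the variable $e^{a_j\omega_j}$ runs over an interval $I_j\subset[1,2]$ of length at least $a_j/(2d)$. Expansion in the Legendre polynomials of $I_j$ shows that, for a polynomial of degree at most $n_j$, the mean square on the unit circle is at most $(C/a_j)^{2n_j}$ times the mean square on $I_j$. Apply this in each variable. Since $\prod_{j<d}(C/a_j)^{n_j}\leq e^{C\epsilon\tau}$, we get
\[
\|Y\phi\|_{L^2(U)}\geq c\,|P|\,|b|\exp\Big(\frac\tau{4d^{3/2}}-C\epsilon\tau\Big).
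\]
Fix $\epsilon$ so that the exponent is at least $\tau/(8d^{3/2})$.

Let $\check\phi(x)=\phi(-x)$. On the support of $\check\phi$ we have $x\cdot\omega\leq0$ for $\omega\in U$, so $|Y\check\phi|\leq\tau^d|P||b|$ on $U$. Finally, $\|\phi\pm\check\phi\|^2=2|P||b|^2$ and $|P|=(2\tau)^{-d}|Q|$. For $\tau\geq C$ the functions $\phi+\check\phi$ and $\phi-\check\phi$ therefore form the two required spaces.
\end{proof}

For the rest of this section $d=3$. For $x\in6Q$, integrating first in $y_1$ gives
\[
\int_{6Q}\frac{dy}{|x-y|}\leq Ca_3\int_{-6a_2}^{6a_2}\log\frac C{|x_2-y_2|}\,dy_2\leq Ca_2a_3L_2 .
\]
By Schur's test this bounds the norm of $1_{6Q}(-\Delta)^{-1}1_{6Q}$. Equivalently,
\begin{equation}\label{eq:hardy}
\int_{6Q}|w|^2\leq Ca_2a_3L_2\,\|\nabla w\|^2,\qquad w\in H^1(\R^3).
\end{equation}

\begin{prop}\label{prop:large}
For $H_{K,g}$ and $\tau\geq C\kappa$, we have $\mu_j^\pm(B(\tau))\geq e^{c\tau}$ for $1\leq j\leq\lceil c\Phi(\tau)/\tau\rceil$.
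\end{prop}

\begin{proof}
Let $w$ be the minimizer in \eqref{eq:var}. By \eqref{eq:hardy},
\[
\int_K|f|^2\leq2\int_K|w|^2+2\int_K|f-w|^2\leq C\big(a_2a_3L_2+g^{-1}\big)\langle T(i\tau)f,\bar f\rangle .
\]
Since $|Q|=8a_2a_3$, this gives $B(\tau)\geq ce^{-\kappa}B_0(\tau)$. Now use \eqref{eq:comp} and Lemma \ref{lem:lower}.
\end{proof}

\subsection{Strict monotonicity for obstacles}

Write $\mu_j^\pm(\tau)=\mu_j^\pm(B(\tau))$. Then
\begin{equation}\label{eq:prod}
|\det S(i\tau)|=\prod_j\big(1+\mu_j^+(\tau)\big)\prod_j\big|1-\mu_j^-(\tau)\big| .
\end{equation}
The first product is large by Proposition \ref{prop:large}. To control the second, we show that no $\mu_j^-$ stays close to $1$ for long.

\begin{lm}\label{lem:mono}
Let $g=\infty$. With $\eta=ca_3/(a_2L_2)\leq1$, we have
\[
B((1+\epsilon)\tau)\geq(1+\eta\epsilon^2)\,B(\tau),\qquad\tau>0,\quad0<\epsilon\leq1 .
\]
\end{lm}

\begin{proof}
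By scaling in \eqref{eq:var} and \eqref{eq:BJ}, the operator $B((1+\epsilon)\tau)$ for $K$ equals the operator $B(\tau)$ for $K'=(1+\epsilon)K$. Let $f=E(-i\tau)v$, and let $w$ and $w'$ be the minimizers in \eqref{eq:var} for $K$ and $K'$. The function $w$ is orthogonal, for $(\cdot,\cdot)_\tau$, to every $H^1$ function vanishing on $K$. Hence
\begin{equation}\label{eq:pyth}
\|w'\|_\tau^2=\|w\|_\tau^2+\|w'-w\|_\tau^2 .
\end{equation}

The body $K$ contains the ball of radius $a_3$ about the origin, and $K'=K+\epsilon K$. So the function
\[
\chi(x)=\big(1-\operatorname{dist}(x,K)/(\epsilon a_3)\big)_+
\]
is supported in $K'\subset6Q$. Since $(1-\chi)w$ vanishes on $K$, we have $(w,\chi w)_\tau=\|w\|_\tau^2$. Since $w'=f$ on $K'$ and $(-\Delta+\tau^2)f=0$, we have $(w',\chi w)_\tau=0$. Therefore
\[
\|w\|_\tau^2\leq\|w'-w\|_\tau\,\|\chi w\|_\tau .
\]
By \eqref{eq:hardy},
\[
\|\chi w\|_\tau^2\leq2\|w\|_\tau^2+\frac2{\epsilon^2a_3^2}\int_{6Q}|w|^2\leq\frac{Ca_2L_2}{\epsilon^2a_3}\,\|w\|_\tau^2 .
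\]
Thus $\|w'-w\|_\tau^2\geq\eta\epsilon^2\|w\|_\tau^2$, and \eqref{eq:pyth} gives the claim.
\end{proof}

\begin{prop}\label{prop:point}
Let $r$ satisfy the hypothesis of case (i) or (ii) of Theorem \ref{thm:main}(c), with $C$ large enough. In case (i) let $s$ be the determinant on even functions, and in case (ii) let $s=\det S$. Then there is $\tau\in[r,2r]$ with
\[
\log|s(i\tau)|\geq c\Phi(\tau).
\]
\end{prop}

\begin{proof}
In case (i), $B$ commutes with $J$ and $s(i\tau)=\prod_j(1+\mu_j^+(\tau))$. The claim follows from Proposition \ref{prop:large}.

Consider case (ii). By \eqref{eq:M} and Lemma \ref{lem:sv}, there is $j_0\leq C\Phi(r)/r$ such that $\sum_{j>j_0}\mu_j^-(\tau)\leq1/2$ for all $\tau\in[r,2r]$. The factors $1-\mu_j^-$ with $j>j_0$ therefore have product at least $1/2$.

Fix $j\leq j_0$ and $0<\delta\leq1/2$. Suppose that $|1-\mu_j^-|\leq\delta$ at two points $\tau<\tau'$ of $[r,2r]$. Lemma \ref{lem:mono} and \eqref{eq:comp} give
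\[
1+\eta\Big(\frac{\tau'-\tau}{2r}\Big)^2\leq\frac{1+\delta}{1-\delta}\leq1+4\delta .
\]
So the set of such points has measure at most $4r\sqrt{\delta/\eta}$. Integrating this distribution bound yields
\[
\frac1r\int_r^{2r}\log_+\frac1{|1-\mu_j^-(\tau)|}\,d\tau\leq C+\log\frac1\eta\leq C\Big(\kappa+\log\frac{a_2}{a_3}\Big).
\]
Together with \eqref{eq:prod} and Proposition \ref{prop:large}, this shows that
\[
\frac1r\int_r^{2r}\log|s(i\tau)|\,d\tau\geq c\Phi(r)-C\,\frac{\Phi(r)}r\Big(\kappa+\log\frac{a_2}{a_3}\Big).
\]
The right side is at least $c\Phi(r)/2$ if the constant in (ii) is large enough. Since $\Phi(2r)\leq8\Phi(r)$, the claim follows.
\end{proof}

\section{PROOFS OF THEOREMS \ref{thm:main}, \ref{thm:lines}, AND \ref{thm:generic}}\label{sec:4}

\subsection{Proof of Theorem \ref{thm:main}}

A function of modulus one on $\R$ can be large on the imaginary axis and have no zeros; $e^{i\lambda^3}$ is an example. The sign in \eqref{eq:sjensen} excludes this behavior.

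\begin{lm}\label{lem:zeros}
Given $c_0,C_0>0$, there are $A\geq1$ and $c_1>0$ with the following property. Let $s$ be holomorphic near the closed upper half-plane, with $|s|=1$ on $\R$ and $|s(-\bar z)|=|s(z)|$. Let $M>0$, and suppose that $u=M^{-1}\log|s|$ satisfies $u(i)\geq c_0$ and
\[
\int_0^\pi u(te^{i\theta})\,d\theta\geq0,\qquad
\int_0^\pi u_+(te^{i\theta})\,d\theta\leq C_0\max(t^2,t^3)\qquad(A^{-1}\leq t\leq A).
\]
Then $s$ has at least $c_1M$ zeros with $\im z>0$ and $|z|<A$.
\end{lm}

\begin{proof}
Suppose not. Then there are pairs $(s_k,M_k)$ satisfying the hypotheses with $A=k$, such that $s_k$ has fewer than $M_k/k$ zeros in the half-disc of radius $k$. Extend $s_k$ meromorphically by Schwarz reflection, so that $u_k(\bar z)=-u_k(z)$. The total variation of $\Delta u_k$ in $|z|<k$ is at most $4\pi/k$. The two integral hypotheses give
\[
\int_0^{2\pi}|u_k(te^{i\theta})|\,d\theta\leq4C_0\max(t^2,t^3),\qquad k^{-1}\leq t\leq k .
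\]
Hence a subsequence converges, as distributions on $\C\setminus\{0\}$, to a harmonic function $u$. It obeys the same bound for all $t>0$.

By its Fourier expansion in $\theta$, the function $u$ is a sum of homogeneous harmonic polynomials of degrees $2$ and $3$. The symmetries $u(\bar z)=-u(z)$ and $u(-\bar z)=u(z)$ force $u(z)=b\im z^3$. The integrals of $u$ over upper half-circles are nonnegative, and $\int_0^\pi\sin3\theta\,d\theta>0$. So $b\geq0$, and $u(i)=-b\leq0$.

On the other hand, each $u_k$ is subharmonic in the upper half-plane. Testing against a smooth radial probability density supported near $i$ gives $u(i)\geq\varlimsup u_k(i)\geq c_0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a) and (c)]
The lower bound in (a) is Proposition \ref{prop:free}. The eigenvalue $\mu_1^-(\tau)$ is continuous, and it tends to $0$ as $\tau\to0$ because $S(0)=I$. By Proposition \ref{prop:large} it exceeds $1$ at $\tau=C\kappa$. Hence $\det S(i\tau)=0$ for some $0<\tau<C\kappa$, which proves the upper bound in (a).

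For (c), take $s$ and $\tau$ from Proposition \ref{prop:point}. We apply Lemma \ref{lem:zeros} to $z\mapsto s(\tau z)$ with $M=\Phi(\tau)$. Whenever $t\tau\geq1$,
\[
\Phi(t\tau)\leq2\max(t^2,t^3)\,\Phi(\tau).
\]
So by Proposition \ref{prop:3d} the hypotheses hold with absolute constants $c_0,C_0$, provided $\tau\geq A$. Here $A$ is the absolute constant that the lemma associates with $c_0,C_0$. We obtain
\[
n_{K,g}(A\tau)\geq n_s(A\tau)\geq c_1\Phi(\tau).
\]
Now enlarge the constant in (i) and (ii). For any $r$ as in the theorem we can then choose such a $\tau\geq A$ in $[r/(2A),r/A]$. This gives $n_{K,g}(r)\geq c_1(2A)^{-3}\Phi(r)$.
\end{proof}

\subsection{Generic potentials}

Now $d\geq2$ is arbitrary. We first treat the box itself.

\begin{prop}\label{prop:box}
For $W=1_{Q_0}$ we have $\varliminf_{r\to\infty}r^{-d}N_W(r)\geq c\,\Gamma(K)$.
\end{prop}

\begin{proof}
Since $W$ is even, $A(\lambda)$ commutes with $J$. If $d$ is even let $G=F_W$. If $d$ is odd, let $G$ be the determinant of $I+A$ on the eigenspace where $J=i^{d-3}$. For large $|\lambda|$ in the closed upper half-plane, $G$ is holomorphic and its zeros are zeros of $F_W$. We claim that for large $|\lambda|$ and $\tau$, with threshold depending on $K$ and $m$,
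\begin{equation}\label{eq:G}
\log|G(\lambda)|\leq C\Phi(|\lambda|),\qquad
\log|G(i\tau)|\geq c\Phi(\tau),\qquad
|\log G(\lambda)|\leq C|\lambda|^{d-1}\quad(\lambda\text{ real}),
\end{equation}
where $\log G$ is a continuous branch on each half-line.

The first bound follows from \eqref{eq:Fupper}. For the second, note that $T(i\tau)\geq W/2$ for $\tau\geq1$, so that $B(\tau)\geq c|Q|B_0(\tau)$. By \eqref{eq:BJ}, the factors of $G(i\tau)$ are $1+\mu$ if $d$ is odd and $1\pm im\mu$ if $d$ is even. Here $\mu\geq0$ runs over the eigenvalues of $B(\tau)$ on the space in question. Each factor has modulus at least $\max(1,\mu)$, and Lemma \ref{lem:lower} applies.

For the third bound let $\lambda$ be real. The operator $|\lambda|^{d-2}E(\lambda)E(\lambda)^*$ is a constant multiple of $\im R_0(\lambda)$. So \eqref{eq:free} gives $\|A(\lambda)\|\leq C/|\lambda|$, and eventually $\|mA(\lambda)\|\leq1/2$. Define $\log G$ by the power series of the logarithm. Then $|\log G|\leq2\sum_j\sigma_j(mA)\leq C|\lambda|^{d-1}$, by Lemma \ref{lem:sv}. This proves \eqref{eq:G}.

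It now suffices to find a dimensional constant $c>0$ such that, for all large $\tau$, the function $G$ has at least $c\Phi(\tau)$ zeros in $\{\tau/2<|\lambda|<2\tau,\ \im\lambda>0\}$. Suppose there is none. Then for each $k$ we can choose $K$, $m$ and an arbitrarily large $\tau$ for which there are fewer than $\Phi(\tau)/k$ such zeros. Take $\tau$ so large that \eqref{eq:G} holds on the half-annulus, and that $|\log G|\leq\Phi(\tau)/k$ on its two real sides.

On the annulus $\Omega=\{1/2<|z|<2\}$ set
\[
u_k(z)=\frac{\log|G(\tau z)|}{\Phi(\tau)}\quad(\im z>0),\qquad u_k(z)=0\quad(\im z\leq0).
\]
Then $u_k\leq C$ and $u_k(i)\geq c$. For $\varphi\in C_c^\infty(\Omega)$, Green's formula and the Cauchy--Riemann equations give
\[
\Phi(\tau)\int u_k\,\Delta\varphi
=2\pi\sum_{\substack{G(\tau z)=0\\ \im z>0}}\varphi(z)
+\int_\R\Big(\arg G(\tau x)\,\partial_x\varphi-\log|G(\tau x)|\,\partial_y\varphi\Big)dx .
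\]
Thus $\Delta u_k$ is a sum of measures and first derivatives of measures, all of mass $O(1/k)$. Their logarithmic potentials tend to zero in $L^1_{\rm loc}$. Hence $u_k=h_k+o(1)$ in $L^1_{\rm loc}(\Omega)$, with $h_k$ harmonic.

By the mean value property, the $h_k$ are locally uniformly bounded above and tend to zero in the lower half of $\Omega$. By Harnack's inequality and unique continuation they tend to zero locally uniformly in $\Omega$. The sub-mean inequality at $i$ then gives $\varlimsup u_k(i)\leq0$, a contradiction.
\end{proof}

We use Cartan's estimate in the following form, which follows from the Riesz decomposition and \cite[Lecture 11]{L}. Let $\psi\leq0$ be subharmonic in $|z|<4\rho$, with $\max_{|z|\leq\rho}\psi\geq-\delta$, where $\delta>0$. Then for $H\geq1$ the set $\{|z|\leq\rho:\psi(z)<-H\delta\}$ is covered by discs whose radii sum to at most $C\rho e^{-cH}$.

\begin{proof}[Proof of Theorem \ref{thm:lines}]
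Define
\[
\psi_r(z)=\frac1{2\pi\Phi(r)}\int_0^\pi\log|F_{V_z}(re^{i\theta})|\,d\theta .
\]
For $|z|<2r^{1/2}$ we have $\|V_z\|_\infty=O(r^{1/2})$. So for large $r$ the function $\psi_r$ is subharmonic in this disc, and $\psi_r\leq C$ there by \eqref{eq:Fupper}. Proposition \ref{prop:box} and \eqref{eq:jensen} give $\psi_r(1)\geq2c_2$ for large $r$, where $c_2>0$ depends only on $d$.

Fix $\rho\geq1$. The function $M_r(t)=\max_{|z|\leq t}\psi_r(z)$ is convex in $\log t$, and $2c_2\leq M_r(t)\leq C$ for $1\leq t\leq r^{1/2}$. Hence for large $r$,
\[
M_r(4\rho)-M_r(\rho)\leq\frac C{\log r}.
\]
Apply Cartan's estimate to $\psi_r-M_r(4\rho)$. It shows that the set $\{|z|\leq\rho:\psi_r(z)<c_2\}$ is covered by discs whose radii sum to at most $C\rho r^{-c}$.

These bounds are summable along $r=2^k$. Let $\rho$ run through the positive integers. We conclude that, outside a set of one-dimensional Hausdorff measure zero, $\psi_{2^k}(z)\geq c_2$ for all large $k$. For such $z$, formula \eqref{eq:jensen} and the monotonicity of $N_{V_z}$ give
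\[
\varliminf_{r\to\infty}\frac{N_{V_z}(r)}{r^d}\geq2^{-d}c_2\,\Gamma(K).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Let $c$ be half the constant of Theorem \ref{thm:lines}. Resonances depend continuously on $V$, so the number of them in an open set is lower semicontinuous in $V$. By Fatou's lemma, so is $N_V(r)$. Hence for each integer $k\geq1$ the set
\[
\mathcal O_k=\big\{V\in L^\infty(K;\F):\ N_V(r)>c\,\Gamma(K)r^d\text{ for some }r\geq k\big\}
\]
is open.

It is also dense. Given $V$, Theorem \ref{thm:lines} provides arbitrarily small real $z$ with $V_z\in\mathcal O_k$, and $V_z$ is real whenever $V$ is. By Baire's theorem the intersection of the sets $\mathcal O_k$ over all $k$, and over all $m\neq0$ if $d$ is even, is a dense $G_\delta$ set. Its elements satisfy the required inequality.
\end{proof}

\end{document}
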